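\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\jb}{\langle b\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\EE}{\mathbb E}

\title{Finite-time singularity formation for viscous threads}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The radius of a liquid thread moved by surface tension obeys a stretching equation with transport:
\[\p_t h+\bar u\,\p_z h=hR(h).\]
We study it with $\bar u$ and $R$ given by the full three-dimensional free boundary Stokes system. For an open and dense set of smooth, periodic, axisymmetric shapes, we prove that every sufficiently slender thread of that shape breaks in finite time. There is no external force, and the singularity is stable under axisymmetric perturbations. Its rate and profile do not depend on the data and are the ones predicted by Papageorgiou in 1995.
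\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The breaking of a liquid thread is among the most familiar singularities in fluid mechanics. For very viscous liquids it has a precise formal theory \cite{Pap,EF}, which is accurate enough to be used for measuring viscosity \cite{MT}. In this paper we prove that the Stokes equations have this singularity.

Our starting point is the work of Bianchini and Elgindi \cite{BE}. They showed that equations $\p_t\omega=\omega R(\omega)$ with $R$ linear nearly always have singular solutions, sometimes in spite of a dissipated energy. They asked what happens to strictly positive solutions of a dissipative model, what happens when transport is restored, and whether physical systems can be reached. A thread raises these three issues together. Its radius is strictly positive, its area is dissipated, and incompressibility gives
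\[\p_t h+\bar u\,\p_z h=hR(h),\qquad R(h)=-\tfrac12\p_z\bar u,\]
where $\bar u$ is the mean axial velocity. Here $R$ is nonlinear as well as nonlocal, so the criterion of \cite{BE} does not apply. As there, we follow a logarithm along particles and use a convexity property to bound the stretching from below.

Singularities from smooth data have recently been announced for the Euler equation \cite{OpenAI,ABC}, using specially prepared data with infinitely many scales. Finite-time rupture has been proved for the thin-film equation with mobility exponent below one \cite{TF}; see also \cite{CENV}. For viscous free boundary flows one has splash singularities \cite{splash,GG}, in which two parts of the fluid collide, and a result excluding the uniform collapse of a filament \cite{CCFF}. To our knowledge, the capillary breakup of an unforced viscous thread had been proved only in one-dimensional approximations, beginning with \cite{Ren}.

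\subsection{Organization of the Paper}

Section \ref{General} states the main result, Theorem \ref{Main}, and gives examples. In Section \ref{Radius} we write the Stokes system as an ordinary differential equation along particles with an error term. Section \ref{Breakup} proves that the thread breaks. The main point there is that the neck thins fast enough to remain slender. Section \ref{Universal} identifies the rate and the profile.

\section{General Threads}\label{General}

Let $(r,z)$ be cylindrical coordinates with $z\in\mathbb R/L\mathbb Z$. The fluid occupies $\Omega(t)=\{r<h(z,t)\}$ and satisfies
\begin{equation}\label{Stokes}
\begin{cases}
\operatorname{div}\Sigma=0,\quad \operatorname{div}u=0,\quad \Sigma=\nabla u+\nabla u^T-pI&\text{in }\Omega(t),\\
\Sigma\mathbf n=-6\kappa\mathbf n,\quad \p_th+u^z\p_zh=u^r&\text{on }\p\Omega(t).
\end{cases}
\end{equation}
Here $\mathbf n$ is the outer normal and $\kappa$ is the sum of the principal curvatures, equal to $1/h$ on a cylinder. The viscosity is $1$ and the surface tension is $6$; other values amount to a change of the unit of time. The velocity is periodic, axisymmetric and without swirl. This determines it up to an axial translation, which we fix by $\int_\Omega u^z=0$.

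We use the standard local theory. Smooth positive data give a unique smooth solution on a maximal interval $[0,T)$, and if $T<\infty$ then $\|h\|_{C^4}+\|1/h\|_{L^\infty}$ is unbounded. See \cite{GP,Sol} for bounded drops; the periodic case is no different. Indeed, by Schauder theory $h\mapsto u^r-u^z\p_zh$ maps positive functions of class $C^{k+1,1/2}$ smoothly to $C^{k,1/2}$ for each $k\ge1$. The principal part of its linearization is $-3(1+(\p_zh)^2)^{-1/2}|\p_z|-u^z\p_z$, so the parabolic theory of \cite[Chapter 8]{Lun} applies in little H\"older spaces.

We assume the following about the initial shape.

\begin{hypothesis}
The function $H\in C^\infty(\mathbb R/\mathbb Z)$ is strictly positive, attains its minimum at exactly one point, and has $H''>0$ there.
\end{hypothesis}

This holds on an open and dense set of positive smooth functions. To describe the singularity, put
\[\xi_q(x)=(x-1)^{1/2}(x+q)^{q/2},\qquad x\ge1.\]
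We will see in Lemma \ref{PsiLemma} that exactly one $q=q_*$ in $[1,5)$ solves
\begin{equation}\label{qstar}
\int_1^\infty x^{-4}\,d\xi_q(x)=\Big(1-\frac1q\Big)\int_1^\infty x^{-3}\,d\xi_q(x),
\end{equation}
and that $3<q_*<3.59$. Let $\beta=(q_*-3)/2$, and define the even function $\Phi:\mathbb R\to[1,\infty)$ by
\[|\hat z|=\int_1^{\Phi(\hat z)}x^{-2}\,d\xi_{q_*}(x).\]

\begin{theorem}\label{Main}
Let $H$ satisfy the Hypothesis. There is $\eps_0>0$, uniform on a $C^\infty$ neighborhood of $H$, such that for $0<\eps<\eps_0$ the solution of \eqref{Stokes} with $L=1/\eps$ and $h(z,0)=H(\eps z)$ breaks at a finite time $T$. More precisely, it is smooth on $[0,T)$, its minimum $h_0(t)$ is attained at a single point $z_0(t)$, and:
\begin{enumerate}
\item $h_0(t)/(T-t)\to 1/(q_*-1)$ as $t\to T$;
\item there is a length $\ell(t)=(T-t)^{\beta+o(1)}$ such that, locally uniformly in $\hat z$,
\[\frac{h(z_0(t)+\ell(t)\hat z,t)}{h_0(t)}\longrightarrow\Phi(\hat z)\qquad\text{as }t\to T;\]
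\item the breakup is isolated: $h(z,t)\ge c_\eps\operatorname{dist}(z,z_0(t))^{2/\beta}$ for some $c_\eps>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The function $\Phi$ is the similarity profile of Papageorgiou \cite{Pap}, in the Lagrangian form found in \cite{EF}. His numerical value $\beta\approx0.175$ corresponds to $q_*\approx3.35$. In physical units, the first conclusion is then the law
\[h_0(t)\approx0.0709\,\frac{\text{surface tension}}{\text{viscosity}}\,(T-t).\]
These digits play no role in the proof, which uses no computer assistance.
\end{remark}

\subsection{Some Examples}

\subsubsection{The Plateau--Rayleigh Instability}
Rayleigh \cite{Ray} computed the linear instability of the cylinder $h=1$ for \eqref{Stokes}. The function $H(z)=1+\alpha\cos(2\pi z)$ satisfies the Hypothesis for every $0<\alpha<1$. Thus a sinusoidal perturbation of any such amplitude, however small, ends in breakup if its wavelength is long enough.

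\subsubsection{The One-Dimensional Model}
In the formal limit $\eps\to0$, and with the volume $a$ as a coordinate, \eqref{Stokes} becomes
\begin{equation}\label{model}
\p_th=1-\frac{\lambda(t)}{h},\qquad \lambda=\frac{\int h^{-3}\,da}{\int h^{-4}\,da}.
\end{equation}
The study of breakup in this Lagrangian form goes back to Renardy \cite{Ren}. The model has infinitely many similarity solutions \cite{BLS}, whose linear stability was studied by Eggers \cite{Eg12}. Breakup in \eqref{model} does not by itself imply breakup in \eqref{Stokes}. The approximation needs a small slope, and it discards the terms with the most derivatives.

\subsubsection{A non-example}
A cylinder of radius $1$ and period $L<2\pi$ is a strict local minimizer of area at fixed volume, and it is linearly stable. One should therefore not expect the theorem to hold without a condition on the length.

\section{An equation for the radius}\label{Radius}

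\subsection{Straightening the thread}

Put $\theta=\p_zh$ and $ds=dz/h$, so that $\theta=\p_s\log h$. Let $Y$ be the horizontal position divided by $h$. It ranges over the unit disc, and
\[h\nabla=\nabla_\theta:=(\nabla_Y,\ \p_s-\theta\,Y\cdot\nabla_Y).\]
A bar denotes the mean over the disc, and $\bar u=\overline{u^z}$. Integrate the axial component of $\operatorname{div}\Sigma=0$ between two cross-sections, using $\kappa h\theta=\p_z(h(1+\theta^2)^{-1/2})$. This shows that the total tension is independent of $z$. We call it $6\pi\lambda(t)$, so that
\begin{equation}\label{force}
\overline{h\Sigma_{zz}}+12(1+\theta^2)^{-1/2}=6\lambda/h.
\end{equation}
Let $F=1-\lambda/h$. We subtract the flow of a uniformly stretched cylinder and define $U=(E,w,P)$ by
\[\p_s\bar u=-2F+E,\qquad u-\bar u e_z=FY+w,\qquad hp=2F+6+P.\]
We also write $N=(w^r-\theta w^z)|_{|Y|=1}$.

By incompressibility, $da=h^2(dz-\bar u\,dt)$ defines a coordinate $a$, and $\p_s=h^3\p_a$. From now on \emph{$\p_t$ is taken at fixed $a$}. The kinematic condition and the constancy of $L=\int h^{-2}da$ give the exact version of \eqref{model}:
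\begin{equation}\label{exact}
\p_th=F+N,\qquad \lambda\int h^{-4}\,da=\int(1+N)h^{-3}\,da.
\end{equation}

All triples $U=(E,w,P)$ below are periodic, axisymmetric and without swirl, with $E=E(s)$ and $\overline{w^z}=0$. We set
\[|U|^2(s)=E^2+\overline{|w|^2+|\nabla_0w|^2+P^2},\qquad D_\theta U=E\,e_z\otimes e_z+\operatorname{sym}\nabla_\theta w,\]
and $\|\cdot\|$ is the norm of $L^2(ds)$ over one period. By the trace theorem on the disc, $|U|(s)$ controls the boundary value of $w$ at $s$. Let $\cB_\theta(U,U')$ be the mean over the disc of
\[(2D_\theta U-PI):(E'e_z\otimes e_z+\nabla_\theta w'-\theta\,w'\otimes e_z)+P'\operatorname{tr}D_\theta U.\]
Finally, let
\[\tau(\theta)=\frac{\theta e_r+e_z}{(1+\theta^2)^{1/2}},\qquad\text{so that}\qquad \tau'(\theta)=\frac{e_r-\theta e_z}{(1+\theta^2)^{3/2}}.\]
Outside a mean over the disc, $w$ and $w'$ stand for their values on $|Y|=1$.

\begin{lemma}
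For every triple $U'$,
\begin{equation}\label{weak}
\int\cB_\theta(U,U')\,ds=\int\theta\,\mathcal L(\theta,F)U'\,ds+12\int\p_s\tau(\theta)\cdot w'\,ds.
\end{equation}
Here $\mathcal L$ is a fixed function, smooth in $\theta$ and affine in $F$, whose values are linear forms that are bounded for the norm $|\cdot|$ on a cross-section.
\end{lemma}

\begin{proof}
We have $h\kappa=(1+\theta^2)^{-1/2}-(1+\theta^2)^{-3/2}\p_s\theta$. Test the momentum equation with $w'/h$, and add the integral of \eqref{force} against $E'$. This gives
\begin{multline*}
\int\overline{h\Sigma:(E'e_z\otimes e_z+\nabla_\theta w'-\theta w'\otimes e_z)}\,ds\\
=\int\Big(12\,\p_s\tau\cdot w'+6(1-F)E'-\frac{12(w'^r-\theta w'^z+E')}{(1+\theta^2)^{1/2}}\Big)ds.
\end{multline*}
The definition of $U$ gives $\operatorname{tr}D_\theta U=0$ and
\[h\Sigma=(2D_\theta U-PI)-6I-6F\,e_z\otimes e_z+2\theta(1-2F)\operatorname{sym}(Y\otimes e_z).\]
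Move the last three terms to the right-hand side. Since $\overline{\operatorname{div}_Yw'}=2w'^r$ and $\overline{\p_sw'^z}=0$, the terms on that side other than $12\,\p_s\tau\cdot w'$ cancel when $\theta=0$.
\end{proof}

The next lemma is uniform in the length of the thread. It controls the pressure without changing the boundary values of the test function, which will matter in Section \ref{High}.

\begin{lemma}\label{Coercive}
There are absolute constants $c,C>0$ with the following property. Suppose that the period in $s$ is at least $1$, that $|\theta|\le c$, and that $m>0$ satisfies $|\p_sm|\le cm$. Then for each $U$ there is $U'$ with $w'=m^2w$ on $|Y|=1$ and
\[\|U'/m\|\le C\|mU\|,\qquad \int\cB_\theta(U,U')\,ds\ge c\|mU\|^2.\]
\end{lemma}

\begin{proof}
First let $\theta=0$ and $m=1$. Cut the cylinder into pieces of length between $1$ and $2$. On each piece, $D_0U$ is the symmetric gradient of $w+(\int^sE)e_z$. The skew part of the gradient has mean zero by symmetry, so Korn's inequality bounds the whole gradient. The mean of its $zz$ entry over the disc is $E$. Since $\overline w=0$, Poincar\'e's inequality gives
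\[\int\cB_0(U,U)\,ds=2\int\overline{|D_0U|^2}\,ds\ge c\|(E,w,0)\|^2.\]
On each piece, solve $\operatorname{div}\phi=P-\overline P$ with $\phi\in H^1_0$ and $\|\phi\|_{H^1}\le C\|P\|_{L^2}$. Averaging over rotations and reflections makes $\phi$ axisymmetric and without swirl. Also $\p_s\overline{\phi^z}=0$, so $\overline{\phi^z}=0$. The triple $\hat U=(\overline P,\phi,0)$ has $\operatorname{tr}D_0\hat U=P$, and hence
\[\cB_0(U,\hat U)=\overline{2D_0U:D_0\hat U-P^2}.\]
Thus $U'=U-c_1\hat U$ works for a small absolute $c_1$.

In general, apply this construction to $mU$ and multiply the result by $m$. The errors are at most $C\sup(|\theta|+|\p_sm|/m)\|mU\|^2$.
\end{proof}

\subsection{The local scale}

Suppose that $h$ has a unique, nondegenerate minimum $h_0(t)$, at $a=a_0(t)$. Let $M$ be the period in $a$, which is of order $1/\eps$, and put $b=a-a_0(t)\in[-M/2,M/2]$. Define
\[\sigma=\int_0^t\frac{dt'}{h_0(t')},\qquad b_0=\frac{h_0e^{-\sigma/2}}{\eps},\qquad \jb=(b^2+b_0^2)^{1/2},\qquad \chi=\frac{h^3}{\jb},\qquad\delta=\chi^{9/10}.\]
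Here $b_0$ will be the volume of the neck and $\chi$ the local slenderness. We expect each derivative $\p_s$ to gain a factor $\chi$, and we will prove that it gains $\delta$. Write
\[B=h^2-h_0^2,\qquad \eta_j=\p_s^j\log h,\qquad U_j=\p_s^jU,\qquad\cX=\sum_{j=1}^n\|\delta^{1/2-j}\eta_j\|,\qquad\gamma=\frac1{20}.\]
Until Section \ref{Closing}, we work on a time interval starting at $0$ on which
\begin{equation}\label{boot1}
h\le\Lambda,\quad B\ge\frac{h^2b^2}{\Lambda\jb^2},\quad|\theta|\le\Lambda\chi,\quad\chi\le\Lambda\eps h^\gamma,\quad|\lambda|\le\Lambda h_0,\quad\int_0^\sigma h_0^{\gamma/2}d\sigma'\le\Lambda,
\end{equation}
and
\begin{equation}\label{boot2}
\cX\le\eps^{1/40}.
\end{equation}
We will choose first $\Lambda$, then $n\ge6$, and then $\eps$. The constants $c,C$ and those in $\simeq$ depend \emph{only on $H$}. The constants in $\lesssim$ and $O(\cdot)$ may also depend on $\Lambda$ and $n$. Until Section \ref{Universal}, $o(1)$ tends to zero with $\eps$, uniformly in space and time.

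Call a weight $m>0$ \emph{slow} if $|\p_s\log m|\le\delta$. By \eqref{boot1}, the logarithmic derivatives of $h$, $\chi$ and $e^{h_0/h}$ are $O(\chi)=o(1)\delta$. Products of fixed powers of these functions are therefore slow. For slow $m$, and for $f$ with values in a Hilbert space, we have
\begin{align}
\sup\delta^{-j}|f|&\lesssim\|\delta^{1/2-j}f\|+\|\delta^{-1/2-j}\p_sf\|,\label{sob}\\
\sum_{j=1}^n\|m\delta^{-j}\eta_j\|&\lesssim\|m\delta^{-1}\theta\|+\|m\delta^{-n}\eta_n\|.\label{interp}
\end{align}
For \eqref{sob}, integrate the derivative of $\delta^{-2j}|f|^2$ from its minimum, and bound the minimum using $\int\delta\,ds\ge\int db/\jb\gtrsim1$. For \eqref{interp}, integration by parts shows that $X_j=\|m\delta^{-j}\eta_j\|$ satisfies $X_j^2\lesssim X_{j-1}(X_j+X_{j+1})$ for $1<j<n$.

\begin{lemma}\label{Elliptic}
For slow $m$ and $0\le j\le n-2$,
\[\|m\delta^{-j-1}U_j\|\lesssim\sum_{i=1}^n\|m\delta^{-i}\eta_i\|.\]
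Moreover, $|\eta_j|+|U_{j-1}|\lesssim\cX\delta^j$ for $1\le j\le n-2$. If the bound on $\lambda$ in \eqref{boot1} is not assumed, these estimates hold with an extra factor $1+|\lambda|/h_0$.
\end{lemma}

\begin{proof}
By \eqref{sob}, $|\eta_i|\lesssim\cX\delta^i$ for $i\le n-1$. Differentiating \eqref{weak} gives
\begin{equation}\label{weakj}
\int\cB_\theta(U_j,U')\,ds=\int R_jU'\,ds+12\int\p_s^{j+1}\tau\cdot w'\,ds,
\end{equation}
where
\[R_j=\p_s^j(\theta\mathcal L)-\sum_{i<j}\binom ji(\p_s^{j-i}\cB_\theta)(U_i,\cdot).\]
Recall that $\theta=\eta_1$ and $\p_sF=(1-F)\theta$. For $j\le n-2$, the chain rule gives
\[\delta^{-j-1}\big(|R_j|+|\p_s^{j+1}\tau|\big)\lesssim\Big(1+\frac{|\lambda|}{h_0}\Big)\sum_{i=1}^{n}\delta^{-i}|\eta_i|+\sum_{i<j}\delta^{-i-1}|U_i|.\]
Apply Lemma \ref{Coercive} with the weight $m\delta^{-j-1}$ and use induction on $j$. The pointwise bound follows from the case $m=\delta^{1/2}$ and \eqref{sob}.
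\end{proof}

\subsection{Reduction to equations along particles}

Introduce
\[x=\frac h{h_0},\qquad\zeta=x^2-1=\frac B{h_0^2},\qquad\Pi=\frac{b\,\p_bB}{B},\qquad v=-h_0'(t),\qquad\varrho=\eps^{1/2}h_0^{\gamma/2}.\]
By \eqref{boot1}, both $\varrho$ and $\int\varrho\,d\sigma$ are $o(1)$. The derivative \emph{$\p_\sigma$ is taken at fixed $b$}.

\begin{lemma}\label{ODE}
We have $|a_0'(t)|\lesssim h^2\chi^{-1/5}$ at every point, $|N|\lesssim\varrho x^{\gamma/2}=o(1)$, $|\Pi|\le C$, and
\begin{align}
\p_\sigma\log B&=\frac2{x+1}+O(\varrho),\label{eqB}\\
\p_\sigma\Pi&=-\frac{x-1}{x(x+1)}\,\Pi+O(\varrho),\label{eqPi}\\
1+v+O(\varrho)=\frac\lambda{h_0}&=\frac{\int(1+N)x^{-3}\,db}{\int x^{-4}\,db}.\label{eqv}
\end{align}
\end{lemma}

\begin{proof}
Lemma \ref{Elliptic} gives $|\p_s^jN|+|\p_s^j\theta|\lesssim\delta^{j+1}$ for $j\le2$. The bound on $N$ follows from $\delta\le\chi^{1/2}\lesssim\eps^{1/2}h^{\gamma/2}$, and then \eqref{eqv} follows from \eqref{exact}.

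At fixed $b$, the time derivative of $A=h^2$ is $2h-2\lambda+\cR$, where
\[\cR=2hN+a_0'\,\p_bA=2hN+2a_0'\theta/h.\]
Since $\p_bA(0)=0$ at all times, $\p_b\cR(0)=0$. At $b=0$ we have $|\p_b(hN)|\lesssim\delta^2/h^2$ and, by \eqref{boot1}, $\p_b^2A\gtrsim\chi^2/h^4$. Thus $|a_0'|\lesssim h^2\chi^{-1/5}$ at $b=0$. The function $h^2\chi^{-1/5}=h^{7/5}\jb^{1/5}$ is smallest there, so the bound holds everywhere. It follows that $|\p_s^j\cR|\lesssim h\chi^{-1/5}\delta^{j+1}$ for $j\le2$, and therefore
\[|\p_b^j\cR|\lesssim h\chi^{1/2}\jb^{-j},\qquad j=0,1,2.\]
We claim that
\begin{equation}\label{Rbound}
|\cR(b)-\cR(0)|+|b\,\p_b\cR(b)|\lesssim\varrho B/h_0.
\end{equation}
For $|b|\le b_0$ we have $h\lesssim h_0$, because $|\p_b\log h|\le\Lambda/\jb$. Taylor's formula bounds the left side by a multiple of $\varrho h_0b^2/b_0^2$, which suffices by \eqref{boot1}. For $|b|\ge b_0$ we have $B\gtrsim h^2$, and we use $\chi^{1/2}/h\lesssim\eps^{1/2}h^{\gamma/2-1}\le\varrho/h_0$.

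At fixed $b$, the time derivatives of $B$ and $\p_bB$ are
\[\frac{2B}{h+h_0}+\cR(b)-\cR(0)\qquad\text{and}\qquad\frac{\p_bB}{h}+\p_b\cR.\]
With \eqref{Rbound}, this gives \eqref{eqB}, and also \eqref{eqPi} with the error $O(\varrho(1+|\Pi|))$. Initially $B\simeq\eps^2b^2$ and $|\Pi|\le C$, by the Hypothesis. The coefficient of $\Pi$ in \eqref{eqPi} is nonpositive, so Gr\"onwall's inequality gives $|\Pi|\le C$ at all times.
\end{proof}

\section{Breakup}\label{Breakup}

At the neck, $\chi=\eps h_0^2e^{\sigma/2}$ and $\p_\sigma\log\chi=\frac12-2v$. So the neck becomes more slender exactly when $v>\frac14$. In the model \eqref{model}, the inequality $\Pi\le2$ is preserved. It says that $h^2-h_0^2$ grows no faster than $b^2$. The extreme case $x^2=1+b^2$ has $1+v=4/\pi$, and the proof works because $4/\pi>5/4$.

\subsection{A lower bound for the thinning rate}

\begin{lemma}\label{Rate}
We always have $v\ge-1/100$. There is $\sigma_1$, depending only on $H$, such that $v\ge0.26$ for $\sigma\ge\sigma_1$.
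\end{lemma}

\begin{proof}
The first claim follows from \eqref{eqv} and $x\ge1$.

Let $f(x)=(x-1.27)x^{-4}$ and $x_*=\frac43\cdot1.27\in(\sqrt2,2)$. The function $f$ increases on $[1,x_*]$, and it is positive and decreasing on $[x_*,\infty)$. We have
\[\int_0^\infty f\big(\sqrt{1+\xi^2}\big)\,d\xi=1-1.27\,\frac\pi4>0.\]
Hence we can fix absolute constants $k\ge2$ and $p_0>2$ with
\begin{equation}\label{trunc}
\int_0^kf\big(\sqrt{1+\xi^{p_0}}\big)\,d\xi>0.
\end{equation}
Choose $b_1=c/\eps$ so that $1\le\Pi\le(2+p_0)/2$ for $|b|\le b_1$ at $t=0$. By \eqref{eqPi}, $\Pi\le p_0$ for $|b|\le b_1$ at all times.

Wherever $x\le2$, \eqref{eqB} gives
\[\p_\sigma\log\zeta=2v+\frac2{x+1}+O(\varrho)\ge\frac12.\]
This has two consequences. First, there is $\sigma_1=\sigma_1(H)$ such that $x\ge2$ whenever $|b|\ge b_1/k$ and $\sigma\ge\sigma_1$. Second, if $x(b,\sigma)\le2$, then the same was true at all earlier times, and $\int_0^\sigma\zeta\,d\sigma'\le6$. If also $|b|\le b_1$, then \eqref{eqPi} gives $\Pi\ge e^{-6}-o(1)>0$ at this point.

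Fix $\sigma\ge\sigma_1$ and consider $b>0$. By these two facts, $x$ crosses the level $x_*$ exactly once, at some $b_*\le b_1/k$. Define $\xi_*>1$ by $1+\xi_*^{p_0}=x_*^2$, and put $\xi=\xi_*b/b_*$. If $\xi\le k$ then $b\le b_1$, and $\zeta/b^{p_0}$ is nonincreasing in this range. Hence $\zeta$ lies between $\xi^{p_0}$ and $\xi_*^{p_0}$, on either side of $b_*$. By the shape of $f$,
\[f(x)\ge f\big(\sqrt{1+\xi^{p_0}}\big)\qquad\text{for }\xi\le k.\]
For $\xi\ge k$ we have $f(x)>0$. The same argument applies to $b<0$, so \eqref{trunc} gives $\int x^{-3}db\ge1.27\int x^{-4}db$. Now use \eqref{eqv}.
\end{proof}

\subsection{The shape of the neck}

Let $\psi=h_0^{3-\gamma}/b_0$. The definitions give
\[\p_\sigma\log h_0=-v,\qquad\p_\sigma\log b_0=-v-\tfrac12\le-\tfrac14,\qquad\p_\sigma\log\psi=\tfrac12-(2-\gamma)v.\]
Since $(2-\gamma)\cdot0.26>\frac12$, Lemma \ref{Rate} shows that
\begin{equation}\label{decay}
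h_0(\sigma)\le Ch_0(\sigma')e^{-(\sigma-\sigma')/4},\qquad\psi(\sigma)\le C\psi(\sigma')\qquad\text{for }\sigma'\le\sigma.
\end{equation}
Given $(b,\sigma)$, let $\sigma_b$ be the first time in $[0,\sigma]$ at which $b_0\le|b|$, and let $\sigma_b=\sigma$ if there is none. This is the time at which the particle leaves the neck. Afterwards its radius changes only by a bounded factor.

\begin{lemma}\label{Shape}
At the point $(b,\sigma)$ we have
\begin{equation}\label{shape}
h\simeq h_0(\sigma_b),\qquad\jb\simeq b_0(\sigma_b),\qquad B\simeq\frac{h^2b^2}{\jb^2},\qquad\int_0^\sigma\frac{x-1}{x(x+1)}\,d\sigma'\le C,
\end{equation}
and
\begin{equation}\label{tail}
x\ge c\,(\jb/b_0)^{1/(3-\gamma)}.
\end{equation}
Moreover, \eqref{boot1} holds with $\Lambda$ replaced by a constant that depends only on $H$.
\end{lemma}

\begin{proof}
The relation $\jb\simeq b_0(\sigma_b)$ follows from the definition and $b_0(0)\simeq M$. The quantity $\Gamma=\zeta b_0^2/b^2=Be^{-\sigma}/(\eps b)^2$ is initially comparable to $1$. By \eqref{eqB},
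\begin{equation}\label{eqGamma}
\p_\sigma\log\Gamma=-\frac{x-1}{x+1}+O(\varrho).
\end{equation}
Thus $\zeta\le Cb^2/b_0^2$. Since $b_0$ decays exponentially, $\int_0^{\sigma_b}(x-1)\,d\sigma'\le C$. Therefore $\Gamma\simeq1$ at time $\sigma_b$. This proves \eqref{shape} if $\sigma_b=\sigma$.

If $\sigma_b<\sigma$, then $B\simeq h_0^2$ at time $\sigma_b$. By \eqref{eqB}, $h\ge\sqrt B\ge c\,h_0(\sigma_b)$ at later times, and \eqref{decay} gives $\int_{\sigma_b}^\sigma x^{-1}d\sigma'\le C$. Using \eqref{eqB} again, we get $B\simeq h_0(\sigma_b)^2$. This proves \eqref{shape} in all cases.

We now have $h^{3-\gamma}/\jb\simeq\psi(\sigma_b)$, which lies between $c\psi(\sigma)$ and $C\psi(0)\le C\eps$. This gives \eqref{tail} and $\chi\le C\eps h^\gamma$. Next,
\[|\theta|=\tfrac12h|\p_bB|=\frac{hB|\Pi|}{2|b|}\le C\chi.\]
By \eqref{tail}, $\int x^{-3}db\le Cb_0$. Since $x\le C$ for $|b|\le b_0$, also $\int x^{-4}db\ge cb_0$. Hence $|\lambda|\le Ch_0$ by \eqref{eqv}. The remaining bounds follow from \eqref{decay} and \eqref{shape}.
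\end{proof}

\subsection{Stretching damps high derivatives}\label{High}

It remains to improve \eqref{boot2}. Surface tension prevents a loss of derivatives, and the stretching of the neck damps a derivative of high enough order. The second mechanism is familiar from self-similar implosion \cite{MRRS}.

\begin{lemma}\label{Top}
If $n$ is large in terms of $\Lambda$, then $\cX^2\lesssim\eps^{1/10}$.
\end{lemma}

\begin{proof}
In this proof $C_\Lambda$ denotes constants independent of $n$. With $K=K(\Lambda,n)$ to be chosen, set
\[\omega=\delta^{1-2n}\exp\Big(\frac{3nh_0}{h}-K\min(\sigma,\sigma_1)\Big),\qquad m^2=\frac\omega h,\qquad\cE=\frac12\int\frac{\omega\,\eta_n^2}{(1+\theta^2)^{3/2}}\,ds.\]
The weights $m$ and $m\delta^n$ are slow. Put $\cS=\|m\eta_n\|+\|mU_{n-1}\|+\|m\delta^{n-1}\theta\|$.

\emph{Lower order terms.} Say that $\eta_j$ and $U_{j-1}$ have order $j$. Let $\cQ$ denote any finite sum, with bounded coefficients, of products of two or more such factors in which the orders add up to at least $n$, none exceeds $n$, and at most one exceeds $n-2$. Bounding all factors but the highest pointwise, we get
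\[|\cQ|\lesssim\cX\sum_{j=1}^n\delta^{n-j}(|\eta_j|+|U_{j-1}|).\]
Thus $\|m\cQ\|\le o(1)\cS$, by Lemma \ref{Elliptic} and \eqref{interp}.

Let $G=\p_t\log h=(F+N)/h$. Since $\p_s=h^3\p_a$, we have $[\p_t,\p_s]=3G\p_s$, and so
\[\p_t\eta_n=\p_s^nG+3\sum_{i=1}^n\p_s^{n-i}(G\eta_i).\]
Write $w_{n-1}=\p_s^{n-1}w$. The Leibniz rule gives
\begin{align*}
h\,\p_t\eta_n&=(e_r-\theta e_z)\cdot\p_sw_{n-1}-w^z\p_s\eta_n+(3nF+1-2F)\eta_n+\cQ,\\
\p_s^n\tau&=\p_s(\tau'\eta_n)+\cQ,\\
R_{n-1}&=\p_\theta(\theta\mathcal L)\,\eta_n+\cQ.
\end{align*}
In each remainder the second largest order is at most $n/2+1\le n-2$. In the last line, a term in which only $F$ is differentiated keeps the factor $\theta=\eta_1$.

\emph{The energy inequality.} We have $\p_t(ds)=-3G\,ds$ and $h\p_t\theta=o(1)$. Integrating the term with $w^z\p_s\eta_n$ by parts, we obtain
\[\frac{d\cE}{dt}\le J+\int\frac{m^2\eta_n^2}{(1+\theta^2)^{3/2}}\,(W+C_\Lambda)\,ds+o(1)\cS^2,\]
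where
\[J=\int m^2\eta_n\,\tau'\cdot\p_sw_{n-1}\,ds,\qquad W=3nF+\tfrac12h\,\p_t\log\omega.\]
Use \eqref{weakj} with $j=n-1$ and the test function given by Lemma \ref{Coercive}. Its boundary value is $m^2w_{n-1}$. After an integration by parts, the surface term is $-12J+o(1)\cS^2$. Therefore
\[12J\le-c\|mU_{n-1}\|^2+C_\Lambda\|m\eta_n\|^2+o(1)\cS^2.\]

\emph{The sign of $W$.} Since $b_0$ decreases, Lemma \ref{ODE} gives
\[h\,\p_t\log\jb\le\frac{h|a_0'|}{\jb}\lesssim\chi^{4/5}=o(1).\]
Hence $h\,\p_t\log\delta\ge\frac{27}{10}F-o(1)$. Put $\mu=\lambda/h_0$ and $y=h_0/h\le1$. Then $F=1-\mu y$ and
\[h\,\p_ty=1-\mu-yF+o(1)=-(1-y)\big(\mu(1+y)-1\big)+o(1).\]
It follows that
\[W\le\frac{3n}{10}(1-\mu y)-\frac{3n}2(1-y)\big(\mu(1+y)-1\big)-\frac K2\mathbf 1_{\sigma<\sigma_1}+C_\Lambda.\]
For $\sigma\ge\sigma_1$, Lemma \ref{Rate} gives $\mu\ge5/4$, so that $\mu(1+y)-1\ge\mu/5$. In this range
\[W\le\frac{3n}{10}(1-\mu)+C_\Lambda\le-\frac{3n}{40}+C_\Lambda.\]
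Choose $n$ so large that $3n/40$ dominates all the constants $C_\Lambda$ above. Then choose $K$ so that the same bound on $W$ holds for $\sigma<\sigma_1$. We arrive at
\[\frac{d\cE}{dt}\lesssim\|m\delta^{n-1}\theta\|^2\lesssim\int\frac{\theta^2}{\delta h}\,ds.\]

\emph{Conclusion.} By \eqref{boot1},
\[\frac{\theta^2}{\delta}\,ds\lesssim\chi^{1/10}\frac{db}{\jb}\lesssim\eps^{1/10}h^{\gamma/10}\frac{db}{\jb}.\]
Using $h^3\le C\eps\jb$ for the first integral below and \eqref{tail} for the second, we find
\[\int\frac{\theta^2}{\delta}\,ds\lesssim\eps^{1/10},\qquad\int\frac{\theta^2}{\delta h}\,ds\lesssim\eps^{1/10}h_0^{\gamma/10-1}.\]
By \eqref{decay}, $\int h_0^{\gamma/10-1}dt=\int h_0^{\gamma/10}d\sigma\le C$. At $t=0$ we have $\eta_j=O(\eps^j)$ and $\delta\simeq\eps^{9/10}$, so $\cE(0)\lesssim\cX(0)^2\lesssim\eps^{1/10}$. Thus $\cE\lesssim\eps^{1/10}$ at all times, and \eqref{interp} with the weight $\delta^{1/2}$ finishes the proof.
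\end{proof}

\subsection{Closing the argument}\label{Closing}

At $t=0$, \eqref{boot2} holds strictly, and the bounds in \eqref{boot1} other than the one on $\lambda$ hold with a constant depending only on $H$. The last sentence of Lemma \ref{Elliptic} gives $|N|\le o(1)(1+|\lambda|/h_0)$ at that time. Inserting this in \eqref{exact} yields $|\lambda(0)|\le Ch_0(0)$.

Take $\Lambda$ larger than twice these constants and twice the constant of Lemma \ref{Shape}. Take $n$ from Lemma \ref{Top}, and then take $\eps$ small. The lower bound on $B$ keeps the minimum unique and nondegenerate. By continuity, \eqref{boot1} and \eqref{boot2} hold on the whole interval of existence $[0,T)$. All choices are uniform on a small $C^\infty$ neighborhood of $H$.

By \eqref{decay}, $t=\int_0^\sigma h_0\,d\sigma'\le C$, so $T<\infty$. Since $|v|\le C$, $h_0$ has a limit at $T$. If this limit were positive, the bounds $|\eta_j|\lesssim1$ for $j\le4$ would allow us to continue the solution. Hence $h_0(t)\to0$, and the thread breaks. Since $\p_\sigma\log h_0=-v$ is bounded, we also have $\sigma\to\infty$.

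\section{The rate and the profile}\label{Universal}

We now fix $\eps$ and let $\sigma\to\infty$. Note that $\varrho$ decays exponentially. For $\sigma\ge\sigma_1$ put $q(\sigma)=1+1/v$, and let
\[q_-=\liminf_{\sigma\to\infty}q(\sigma),\qquad q_+=\limsup_{\sigma\to\infty}q(\sigma).\]
By Lemma \ref{Rate}, $1\le q_-\le q_+<5$. Bounds on the past rate restrict the present profile, and the profile determines the present rate through \eqref{eqv}. We will show that this forces $q_-=q_+$.

For $1\le q<5$, let $\EE_q$ denote the expectation on $(0,1)$ with density
\[\pi_q(y)\propto y^{(3-q)/2}(1-y)^{1/2}(1+qy)^{q/2}.\]
This is the normalized image of $x^{-4}\xi_q(x)\,dx$ under $y=1/x$. Define $\bar y(q)=\EE_qy$ and
\[\Psi(q)=\frac{3}{3-4\bar y(q)}.\]
After an integration by parts, \eqref{qstar} reads $\frac43\bar y(q)=1-1/q$, that is, $\Psi(q)=q$.

\subsection{A one-dimensional map}

\begin{lemma}\label{PsiLemma}
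The function $\Psi$ is positive and strictly decreasing on $[1,5)$. It has a unique fixed point $q_*$, and $3<q_*<3.59$. If $1\le q_1\le q_2<5$ satisfy $q_2\le\Psi(q_1)$ and $q_1\ge\Psi(q_2)$, then $q_1=q_2=q_*$.
\end{lemma}

\begin{proof}
Write $Z=1+qy$. A computation gives $\p_y\p_q\log\pi_q=-1/(2yZ^2)$. Hence
\begin{equation}\label{cov}
\bar y'(q)=-\int_0^1\frac{V(y)}{2yZ^2}\,dy<0,\qquad V(y)=\int_0^y(\bar y-y')\pi_q(y')\,dy'>0.
\end{equation}
Since $\bar y(1)=3\pi/16<3/4$, the function $\Psi$ is positive and strictly decreasing.

\emph{Two identities.} We have $\p_y(y(1-y)\pi_q)=Q\pi_q$, where
\[2qQ=-8Z+6q+8-\frac{q(q+1)}Z.\]
Similarly,
\[2q\,\p_y\Big(\frac{y(1-y)\pi_q}Z\Big)=\Big(-6+\frac{4(q+1)}Z-\frac{(q-2)(q+1)}{Z^2}\Big)\pi_q.\]
Both derivatives have integral zero, which gives
\begin{equation}\label{moments}
(q+1)\EE_qZ^{-1}=\frac6\Psi,\qquad(q-2)(q+1)\EE_qZ^{-2}=\frac{6(4-\Psi)}\Psi.
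\end{equation}

\emph{Some values.} We have $\Psi(1)=4/(4-\pi)<14/3$, because $\pi<22/7$. By \eqref{moments}, $\Psi(2)=4$. At $q=3$, the inequality $\EE Z^{-2}\ge(\EE Z^{-1})^2$ becomes $\Psi(4-\Psi)\ge3/2$, so $\Psi(3)<3.59$.

The Beta$(\frac12,\frac32)$ law has first two moments $\frac14$ and $\frac18$, and $\pi_4$ is proportional to its density times $Z^2$. Thus $\EE_4Z^{-1}=2/5$ and $\Psi(4)=3$. The claims about $q_*$ follow, since $3<\Psi(3)<3.59$.

We will twice use the fact that removing an increasing factor from a density increases the expectation of a decreasing function. For $q=14/3$, the density $\pi_q$ is proportional to the Beta$(\frac16,\frac32)$ density times $Z^2\cdot Z^{1/3}$. This Beta law has moments $\frac1{10}$ and $\frac7{160}$. Removing $Z^{1/3}$, we get
\[\EE_{14/3}Z^{-1}\le\frac{22/15}{1039/360}=\frac{528}{1039}<\frac9{17},\qquad\text{so that}\qquad\Psi(14/3)>2.\]
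The assumptions on $q_1,q_2$ now give, one after another,
\[q_2<14/3,\qquad q_1\ge2,\qquad q_2\le4,\qquad q_1\ge3,\qquad q_2<3.59.\]
They also give $q_2\Psi(q_2)\le q_1q_2\le q_1\Psi(q_1)$. It is therefore enough to show that $q\Psi(q)$ is strictly increasing on $[3,3.59]$. On this interval $3\le\Psi\le3.59$.

\emph{The derivative.} The function $Q$ is concave in $y$, and $Q(0)=(5-q)/2$. So $\frac{2\bar y}{5-q}Q-(\bar y-y)$ is concave, vanishes at $0$, and has mean zero. It is therefore first nonnegative and then nonpositive. Integrating it against $\pi_q$ from $0$ to $y$ gives
\[V\le\frac{2\bar y}{5-q}\,y(1-y)\pi_q.\]
By \eqref{cov},
\[-\frac{q\Psi'}{\Psi}\le\Theta:=\frac{\Psi-1}{5-q}\,\EE_q\frac{q(1-y)}{Z^2},\]
and we need $\Theta<1$.

Suppose first that $\Psi\le3.3$. The density $\pi_q$ is proportional to the Beta$(\frac12,\frac32)$ density times $Z^2\cdot(y/Z)^{(4-q)/2}$. Removing the last factor, which is increasing, gives
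\[\Theta\le\frac{2.3}{5-q}\cdot\frac{6q}{8+4q+q^2}.\]
This is less than $1$ when $q^3-q^2+1.8q<40$. The left side is increasing, and it is less than $39.9$ at $q=3.59$.

Suppose next that $\Psi\ge3.3$. Since $q(1-y)=q+1-Z$, \eqref{moments} gives
\[\Theta=6\Big(1-\frac1\Psi\Big)\Big(\frac{4-\Psi}{(q-2)(5-q)}-\frac1{(q+1)(5-q)}\Big)\le6\Big(1-\frac1{3.59}\Big)\Big(\frac{0.7}2-\frac18\Big)<0.98.\qedhere\]
\end{proof}

\subsection{Comparison with the similarity profiles}

For $r\ge1$, let
\[g_r(x)=\frac{4(x+r)}{(r+1)(x+1)}.\]
Then $g_r(1)=2$ and
\begin{equation}\label{xig}
\p_x\log\xi_r=\frac{2x}{(x^2-1)g_r(x)}.
\end{equation}
In other words, the profile $|b|=\xi_r(x)$ has $\Pi=g_r(x)$.

By \eqref{eqPi} and \eqref{shape}, $\Pi\ge c$ for $|b|\le b_1$. From \eqref{eqB} we get $\p_\sigma x=v(x-1)(x+q)/x+O(\varrho x)$. Combining this with \eqref{eqPi}, we find for $|b|\le b_1$ and $\sigma\ge\sigma_1$ that
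\begin{equation}\label{compare}
\p_\sigma\log\frac{\Pi}{g_r(x)}=\frac{x-1}{x(x+1)}\Big(\frac{(r-1)(x+q)}{(q-1)(x+r)}-1\Big)+O(\varrho).
\end{equation}
The expression in parentheses has the sign of $r-q(\sigma)$.

Consider the rescaled profiles $\xi\mapsto x(b_0\xi,\sigma)$. They equal $1$ at $\xi=0$ and satisfy $|\p_\xi\log x|\le C$. So every sequence $\sigma\to\infty$ has a subsequence along which they converge locally uniformly to some $X$. By \eqref{shape} and \eqref{tail}, $X>1$ for $\xi\ne0$ and $X\to\infty$ as $|\xi|\to\infty$. We claim that
\begin{equation}\label{sandwich}
g_{q_+}(X)\le\xi\,\p_\xi\log(X^2-1)\le g_{q_-}(X)\qquad\text{almost everywhere.}
\end{equation}
To see this, fix a large $\sigma_2$ and integrate \eqref{compare} from $\sigma_2$ to $\sigma$ at the label $b=b_0(\sigma)\xi$. Do this once with $r=\inf_{[\sigma_2,\infty)}q$ and once with $r=\sup_{[\sigma_2,\infty)}q$. As $\sigma\to\infty$ the label tends to $0$, so the value of $\Pi/g_r$ at time $\sigma_2$ tends to $1$. The accumulated error is $O(\int_{\sigma_2}^\infty\varrho)$. Letting $\sigma_2\to\infty$ proves \eqref{sandwich}.

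Let $\nu(x)$ be the length of the set $\{X<x\}$. By \eqref{xig} and \eqref{sandwich}, $\nu/\xi_{q_-}$ is nondecreasing and $\nu/\xi_{q_+}$ is nonincreasing. Since $1/x$ is decreasing, this implies
\[\frac43\bar y(q_+)\le\frac{4\int_1^\infty x^{-5}\nu\,dx}{3\int_1^\infty x^{-4}\nu\,dx}=\frac{\int X^{-4}\,d\xi}{\int X^{-3}\,d\xi}\le\frac43\bar y(q_-).\]
The bounds \eqref{tail} and $|N|\lesssim\varrho x^{\gamma/2}$ allow us to pass to the limit in \eqref{eqv} by dominated convergence. Hence the middle expression is the limit of $1/(1+v)=1-1/q$ along the subsequence. Every limit point of $q(\sigma)$ therefore lies in $[\Psi(q_+),\Psi(q_-)]$. Lemma \ref{PsiLemma} now gives
\[q_-=q_+=q_*.\]

\subsection{End of the proof of Theorem \ref{Main}}

We have shown that $-h_0'(t)=v\to v_*:=1/(q_*-1)$, which gives the first conclusion.

By \eqref{sandwich}, every limit profile satisfies $|\xi|=c_\pm\xi_{q_*}(X)$ on $\pm\xi>0$. We must show that the constants depend neither on the side nor on the subsequence. By \eqref{eqGamma}, for $\sigma\ge\sigma_2$,
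\[|\log\Gamma(b,\sigma)-\log\Gamma(b,\sigma_2)|\le\frac{Cb^2}{b_0(\sigma)^2}+O\Big(\int_{\sigma_2}^\infty\varrho\,d\sigma'\Big).\]
The function $\Gamma(\cdot,\sigma_2)$ extends continuously to $b=0$. It follows that $\Gamma(0,\sigma)$ tends to some $\Gamma_\infty>0$, and that every limit profile has $X^2-1=\Gamma_\infty\xi^2(1+O(\xi^2))$ near $0$. This determines a single value $c_+=c_-=c_0$. Set $\ell=c_0b_0/h_0^2$. Since
\[z-z_0=\int_0^b\frac{db'}{h^2}=\frac{b_0}{h_0^2}\int_0^{b/b_0}x^{-2}\,d\xi,\]
the rescaled radius converges to $\Phi$. Moreover, $\p_\sigma\log\ell=v-\frac12$ and $\p_\sigma\log h_0=-v$, so
\[\frac{\log\ell}{\log h_0}\longrightarrow\frac1{2v_*}-1=\beta.\]
This is the second conclusion.

Finally, let $\beta'=\beta/2$. For large $\sigma$,
\[\p_\sigma\log(h_0^{2+\beta'}/b_0)=\tfrac12-(1+\beta')v>0.\]
Thus $b_0\le C_\eps h_0^{2+\beta'}$ at all times, and \eqref{shape} gives $|b|\le C_\eps h^{2+\beta'}$. Therefore
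\[|z-z_0|=\Big|\int_0^b\frac{db'}{h^2}\Big|\le C_\eps|b|^{\beta'/(2+\beta')}\le C_\eps h^{\beta'},\]
which is the third conclusion.\qed

\section{Some Concluding Remarks}

The proof never linearizes about the self-similar solution, and the data need not be close to it. A one-sided bound on the profile forces the neck to stretch, the stretching keeps the thread slender, and slenderness preserves the one-sided bound.

Theorem \ref{Main} does not cover fluids with inertia. The Reynolds number of the neck is proportional to $\ell^2/(T-t)$, and this diverges because $\beta<\frac12$. For the Navier--Stokes equations, the regime described here is therefore expected to give way at very small radius to the similarity solution of Eggers \cite{Eg93}. The tension $\lambda$ then depends on $z$, and we know of no substitute for Lemma \ref{Rate}. We have also left out perturbations that are not axisymmetric. A long thread bends at little cost, so Lemma \ref{Coercive} would have to be changed to treat them.

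\begin{thebibliography}{99}

\bibitem{ABC} {\sc L.~Alp\"oge, T.~Buckmaster, and M.~P. Coiculescu}, {\em Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772 (2026).

\bibitem{BE} {\sc R.~Bianchini and T.~M. Elgindi}, {\em Finite-time singularity formation for scalar stretching equations}, arXiv:2407.16450 (2024).

\bibitem{BLS} {\sc M.~P. Brenner, J.~R. Lister, and H.~A. Stone}, {\em Pinching threads, singularities and the number 0.0304\dots}, Phys. Fluids, 8 (1996), pp.~2827--2836.

\bibitem{splash} {\sc A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo, and J.~G\'omez-Serrano}, {\em Splash singularities for the free boundary Navier--Stokes equations}, Ann. PDE, 5 (2019), article 12.

\bibitem{CENV} {\sc P.~Constantin, T.~Elgindi, H.~Nguyen, and V.~Vicol}, {\em On singularity formation in a Hele-Shaw model}, Comm. Math. Phys., 363 (2018), pp.~139--171.

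\bibitem{CCFF} {\sc A.~C\'ordoba, D.~C\'ordoba, C.~Fefferman, and M.~A. Fontelos}, {\em A geometrical constraint for capillary jet breakup}, Adv. Math., 187 (2004), pp.~228--239.

\bibitem{Eg93} {\sc J.~Eggers}, {\em Universal pinching of 3D axisymmetric free-surface flow}, Phys. Rev. Lett., 71 (1993), pp.~3458--3460.

\bibitem{Eg12} {\sc J.~Eggers}, {\em Stability of a viscous pinching thread}, Phys. Fluids, 24 (2012), 072103.

\bibitem{EF} {\sc J.~Eggers and M.~A. Fontelos}, {\em Singularities: Formation, Structure, and Propagation}, Cambridge University Press, 2015.

\bibitem{TF} {\em Finite-time rupture for the thin-film equation for $0<n<1$}, arXiv:2612.11577 (2026).

\bibitem{GG} {\sc Y.~Giga and Z.~Gu}, {\em On existence of a collapsed bubble with surface tension in viscous incompressible fluid}, arXiv:2606.31266 (2026).

\bibitem{GP} {\sc M.~G\"unther and G.~Prokert}, {\em Existence results for the quasistationary motion of a free capillary liquid drop}, Z. Anal. Anwendungen, 16 (1997), pp.~311--348.

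\bibitem{Lun} {\sc A.~Lunardi}, {\em Analytic Semigroups and Optimal Regularity in Parabolic Problems}, Birkh\"auser, 1995.

\bibitem{MT} {\sc G.~H. McKinley and A.~Tripathi}, {\em How to extract the Newtonian viscosity from capillary breakup measurements in a filament rheometer}, J. Rheol., 44 (2000), pp.~653--670.

\bibitem{MRRS} {\sc F.~Merle, P.~Rapha\"el, I.~Rodnianski, and J.~Szeftel}, {\em On the implosion of a compressible fluid II: Singularity formation}, Ann. of Math. (2), 196 (2022), pp.~779--889.

\bibitem{OpenAI} {\sc OpenAI}, {\em Finite time blowup for the Euler equation}, preprint (2026).

\bibitem{Pap} {\sc D.~T. Papageorgiou}, {\em On the breakup of viscous liquid threads}, Phys. Fluids, 7 (1995), pp.~1529--1544.

\bibitem{Ray} {\sc Lord Rayleigh}, {\em On the instability of a cylinder of viscous liquid under capillary force}, Phil. Mag., 34 (1892), pp.~145--154.

\bibitem{Ren} {\sc M.~Renardy}, {\em Some comments on the surface-tension driven break-up (or the lack of it) of viscoelastic jets}, J. Non-Newtonian Fluid Mech., 51 (1994), pp.~97--107.

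\bibitem{Sol} {\sc V.~A. Solonnikov}, {\em On quasistationary approximation in the problem of motion of a capillary drop}, in Topics in Nonlinear Analysis, Birkh\"auser, 1999, pp.~643--671.

\end{thebibliography}
\end{document}
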